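\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\reg}{\mathrm{reg}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Mishchenko--Fomenko systems with arbitrary shift]{On the fibres and quantizations of Mishchenko--Fomenko systems with arbitrary shift}
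\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every element $a$ of a complex semisimple Lie algebra $\g$ determines a Poisson-commutative Mishchenko--Fomenko subalgebra $\F_a\subseteq S(\g)$. Vinberg's quantization problem asks for a commutative subalgebra of $U(\g)$ whose associated graded algebra is $\F_a$. Solutions are known for regular $a$, and for all $a$ in types $A$ and $C$. We solve the problem for every $\g$ and every $a$, and in a strong form: there is an algebra embedding $\F_a\rightarrow U(\g)$ that is right inverse to the symbol map.

The proof is uniform and rests on the fibres of the Mishchenko--Fomenko map, which we show to be pure-dimensional for every shift. We combine this with the properness of the Hitchin map to determine the $\g_a$-invariant endomorphisms of a critical level module induced from $a$. The result is a quantization of a normal finite extension of $\F_a$. A rigidity theorem then shows that this quantization is isomorphic to its classical limit.
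\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}
\subsection{Context and main results}
Let $\g$ be a complex semisimple Lie algebra of rank $r$, let $b$ be the dimension of a Borel subalgebra, and identify $S(\g)$ with $\C[\g]$. Given $a\in\g$, one expands the shifted invariant polynomials $f(x+\lambda a)$ in powers of $\lambda$. The coefficients generate a Poisson-commutative subalgebra $\F_a\subseteq S(\g)$ and define a map $F_a:\g\rightarrow\C^b$ \cite{MF}. For regular $a$, Moreau \cite{Moreau} proved that $F_a$ is flat, using \cite{CMbicone} and extending work of Ovsienko \cite{Ovsienko}. Crooks and R\"oser \cite{CR} build on this to study the singularities and irreducible components of the fibres. Much of the interest in these fibres comes from representation theory, through a question of Vinberg \cite{Vinberg}: is there a commutative subalgebra of $U(\g)$ whose associated graded algebra is $\F_a$?

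The first answers were obtained in classical types \cite{NO,Tarasov}. Rybnikov \cite{Rybnikov} and Feigin, Frenkel, and Toledano Laredo \cite{FFT} then used the centre at the critical level to construct a commutative subalgebra $\mathcal{A}_a\subseteq U(\g)$ with $\gr\mathcal{A}_a\supseteq\F_a$. Equality holds for regular $a$, and \cite[Conjecture 1]{FFT} predicts that it always holds. This was confirmed in type $A$ by Futorny and Molev \cite{FM}, and in type $C$ by Molev and Yakimova \cite{MY}, who also give sufficient conditions in other types. The algebra $\F_a$ is polynomial for regular $a$ and in types $A$ and $C$. For a singular $a$ in general it need not even be normal (see Section \ref{sub:so10}), and a quantization must account for the relations among its generators. Our main result answers Vinberg's question in all cases.

\begin{thm}\label{thm:main}
For every $a\in\g$, there is an injective algebra homomorphism $Q_a:\F_a\rightarrow U(\g)^{\g_a}$ such that $Q_a(g)$ has symbol $g$ for each non-zero homogeneous $g\in\F_a$. In particular, $Q_a(\F_a)$ is a commutative subalgebra of $U(\g)$ with associated graded algebra $\F_a$.
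\end{thm}

Here $\g_a$ is the centralizer of $a$. The theorem provides commuting lifts of the generators of $\F_a$ that satisfy every polynomial relation satisfied by the generators themselves. We do not claim that $Q_a(\F_a)=\mathcal{A}_a$. The conjecture of \cite{FFT} concerns that particular subalgebra, and it is neither used nor proved here.

The first step is to control the fibres of $F_a$ when $a$ is singular. Set $\delta:=\frac{1}{2}(\dim\g_a-r)$.

\begin{thm}\label{thm:fibres}
For every $a\in\g$, the image of $F_a$ is a closed subvariety of codimension $\delta$ in $\C^b$, and every non-empty fibre has pure dimension $b-r+\delta$.
\end{thm}

The case $\delta=0$ is Moreau's theorem. The dimension of the image is known from Bolsinov's criterion \cite{Bolsinov} and the solution of Elashvili's conjecture (see \cite{CMindex}), but we do not need these results. The two theorems and their proofs have the following consequences.

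\begin{cor}\label{cor:free}
Let $a\in\g$ be arbitrary.
\begin{itemize}
\item[(i)] The algebra $S(\g)$ is a free $\F_a$-module if and only if $\F_a$ is a polynomial algebra. In that case, $U(\g)$ is free over every subalgebra whose associated graded algebra is $\F_a$. In particular, $U(\g)$ is free over $\mathcal{A}_a$ for all $a$ in types $A$ and $C$.
\item[(ii)] Every character of $Q_a(\F_a)$ has a non-zero eigenvector in some simple $\g$-module.
\end{itemize}
\end{cor}

We next pass to the space of arcs $V=a+u\g[[u]]$. The coefficients of the series $f(\gamma(u))$, for $f$ invariant and $\gamma\in V$, generate a subalgebra $\F\subseteq\C[V]$. Let $\R$ consist of the elements of $\C[V]$ that are algebraic over $\F$. On the quantum side, $a$ defines a character of $u\g[[u]]$. Inducing it gives a module $\M$ over the affine Kac--Moody algebra at the critical level, and $\g_a$ acts on $\M$ by endomorphisms. The following extends the theorem of Feigin and Frenkel \cite{FF} to an arbitrary shift (compare \cite{FFR} for regular $a$).

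\begin{thm}\label{thm:affine}
The algebra $\E$ of endomorphisms of $\M$ that commute with $\g_a$ is commutative. For the filtration defined in Section \ref{sub:module}, one has $\gr\E=\R$, and $\R$ is the algebra of all invariants of $\g_a\oplus u\g[[u]]$ in $\C[V]$.
\end{thm}

Evaluation maps $\E$ to $U(\g)$. We show that the image quantizes a normal algebra $\R_a$ that is finite over $\F_a$. To cut out a quantization of $\F_a$ itself, we prove that such quantizations are trivial as deformations of commutative algebras.

\begin{thm}\label{thm:rigid}
Let $A\subseteq S(\g)$ be a finitely generated, normal, graded subalgebra, and assume that all fibres of $\g\rightarrow\Spec A$ have dimension $\dim\g-\dim A$. If $\mathcal{C}\subseteq U(\g)$ is a commutative subalgebra with $\gr\mathcal{C}=A$, then there is an algebra isomorphism $Q:A\rightarrow\mathcal{C}$ such that $Q(g)$ has symbol $g$ for each non-zero homogeneous $g\in A$.
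\end{thm}

Several ideas in the proofs have earlier sources. Our bound on fibre dimensions adapts Ginzburg's proof that the global nilpotent cone is isotropic \cite{Ginzburg}. Cohomological obstructions to lifting commuting functions appear in \cite{FT,GvS}. Our way of removing them is to deduce from Raynaud's theorem on cohomological flatness \cite{Raynaud} that they lie in a torsion-free module. The depth argument behind Theorem \ref{thm:rigid} is modelled on Schlessinger's proof of the rigidity of quotient singularities \cite{Schlessinger}.

\subsection{Organization}
Section \ref{sec:found} fixes conventions and records three lemmas from commutative algebra. Section \ref{sec:fibres} proves Theorem \ref{thm:fibres}, together with a version for shifts by polynomials of higher degree. Section \ref{sec:inv} studies $\R$. Its main result is Proposition \ref{prop:key}, which describes the functions that are invariant modulo an element of $\F$. Section \ref{sec:quant} is about quantization. Theorems \ref{thm:affine} and \ref{thm:rigid} are proved in Sections \ref{sub:lift} and \ref{sub:rigid}, and Theorem \ref{thm:main} and Corollary \ref{cor:free} follow in Section \ref{sub:end}. Two examples are given in Section \ref{sec:examples}, and a list of notation comes after them.

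\section{Foundations}\label{sec:found}

\subsection{Conventions}
We write $G$ for the adjoint group of $\g$ and $\langle\cdot,\cdot\rangle$ for the Killing form. Choose free homogeneous generators $f_1,\ldots,f_r$ of $\C[\g]^G$, of degrees $d_1,\ldots,d_r$, and put $F:=(f_1,\ldots,f_r)$. Then $b=\sum_i d_i$. An arbitrary element $a\in\g$ is fixed throughout. With $n:=b-r$, we have
$$\dim\g=2n+r\quad\text{and}\quad\dim Ga=2(n-\delta).$$

We use the following results of Kostant \cite{Kostant}. Each fibre of $F$ is a finite union of adjoint orbits. The gradients $\nabla f_i(x)$ commute with $x$. They are linearly independent exactly when $x$ is regular, and then they form a basis of $\g_x$. More precisely, a suitable volume form on $\g$ gives an identification
\begin{equation}\label{eq:Kostant}
\nabla f_1(x)\wedge\cdots\wedge\nabla f_r(x)=\pi_x^{\wedge n},\qquad\pi_x:=\langle x,[\cdot,\cdot]\rangle
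\end{equation}
(see \cite[Section 1.2]{MY}).

An element of $V:=a+u\g[[u]]$ is written as $\gamma=a+\sum_{j\geq1}\gamma_ju^j$. The algebra $\C[V]$ of polynomials in the coordinates of the $\gamma_j$ is graded by giving $\gamma_j$ \emph{weight} $j$. The expansion
$$f_i(\gamma)=f_i(a)+\sum_{j\geq1}f_{ij}(\gamma)u^j$$
defines elements $f_{ij}\in\C[V]$ of weight $j$. For $D\geq1$, let $V_D\subseteq V$ be the set of polynomials of degree at most $D$. We regard $\C[V_D]$ both as a quotient of $\C[V]$ and as the subalgebra generated by the coordinates of $\gamma_1,\ldots,\gamma_D$. It contains all elements of weight at most $D$. Identify $\g$ with $V_1$ by $x\mapsto a+ux$. The $f_{ij}$ with $j>d_i$ vanish on $V_1$. The remaining $b$ of them restrict to the components of $F_a$, which generate $\F_a$.

For $\zeta,\eta\in\g((u))$, let $(\zeta,\eta)$ be the coefficient of $u^1$ in $\langle\zeta,\eta\rangle$. Sending $\zeta$ to the function $(\zeta,\cdot)$ gives an isomorphism
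$$S(\mm)\cong\C[V],\qquad\mm:=\g[u^{-1}],$$
under which $\g u^p$ has weight $1-p$.

All graded algebras are non-negatively graded, with $\C$ in degree $0$, and $A_+$ denotes the ideal of elements of positive degree. If $A$ is a finitely generated graded subalgebra of a graded polynomial algebra $S$, then its integral closure in $S$ is graded, normal, and finite over $A$.

\subsection{Some basic results}
In the next two lemmas, $S$ is a graded polynomial algebra in finitely many variables and $A\subseteq S$ is a finitely generated graded subalgebra. We put $W:=\Spec S$ and $k:=\dim S-\dim A$, and we write $W_0\subseteq W$ for the zero locus of $A_+$.

\begin{lem}\label{lem:graded}
Assume that $\dim W_0\leq k$.
\begin{itemize}
\item[(i)] The map $W\rightarrow\Spec A$ is surjective, and its fibres have pure dimension $k$. Every prime of height one in $S$ contracts to a prime of height at most one in $A$.
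\item[(ii)] If $A$ is normal, then there is a graded $A$-linear retraction $\rho:S\rightarrow A$.
\item[(iii)] The $A$-module $S$ is free if and only if $A$ is a polynomial algebra.
\end{itemize}
\end{lem}

\begin{proof}
Choose homogeneous $t_1,\ldots,t_k\in S_+$ whose common zero locus in $W_0$ is the origin. Then $S$ is finite over $A[t]:=A[t_1,\ldots,t_k]$, and comparing dimensions shows that the $t_i$ are algebraically independent over $A$. Hence $W\rightarrow\Spec A\times\C^k$ is finite and surjective. The fibres of $W\rightarrow\Spec A$ are therefore non-empty of dimension at most $k$, and their components cannot have smaller dimension. This gives (i).

If $A$ is normal, the normalized field trace maps $S$ to $A[t]$. Setting $t=0$ then gives $\rho$. If $A$ is polynomial, so is $A[t]$, and the Cohen--Macaulay module $S$ is free over it. Conversely, if $S$ is free over $A$, then $A$ is regular. A regular graded algebra is polynomial.
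\end{proof}

\begin{lem}\label{lem:pure}
Assume that $A$ is normal and that $W_0$ has dimension at most $k$ at some point $w\in W_0$. Let $A'$ be the localization of $A$ at $A_+$. Then $I\OO_{W,w}\cap A'=I$ for every ideal $I\subseteq A'$.
\end{lem}

\begin{proof}
Choose functions $t_1,\ldots,t_k$ whose zero locus in $W_0$ has $w$ as an isolated point. The completion $\widehat{\OO}_{W,w}$ is finite over $\widehat{A'}[[t_1,\ldots,t_k]]$. The latter is a normal domain of the same dimension, so it embeds in $\widehat{\OO}_{W,w}$. The trace provides an $\widehat{A'}$-linear retraction $\widehat{\OO}_{W,w}\rightarrow\widehat{A'}$. It remains to note that $I\widehat{A'}\cap A'=I$.
\end{proof}

The third lemma is the characteristic zero case of a theorem of Raynaud \cite{Raynaud}. We include the short proof.

\begin{lem}\label{lem:Raynaud}
Let $R$ be a discrete valuation ring that is a localization of a finitely generated $\C$-algebra. Let $X$ be a normal integral scheme, proper over $R$, with $\Gamma(X,\OO_X)=R$. Then $R\rightarrow\Gamma(X,\OO_X/\Delta\OO_X)$ is surjective for each non-zero $\Delta\in R$.
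\end{lem}

\begin{proof}
Let $e$ be a common multiple of the multiplicities of the components of the special fibre. Adjoin an $e$-th root $t$ of a uniformizer to obtain $R'$. The generic fibre of $X$ is geometrically integral and normal, so the normalization $X'$ of $X\otimes_RR'$ is integral and $\Gamma(X',\OO_{X'})=R'$. The special fibre of $X'$ is generically reduced by Abhyankar's lemma, and hence reduced because $X'$ is normal. It is geometrically connected by Zariski's connectedness theorem. Thus $\Gamma(X',\OO_{X'}/t)=R'/t$. By induction on $m$, the map $R'\rightarrow\Gamma(X',\OO_{X'}/t^m)$ is surjective for all $m$. The group $\mu_e$ acts on $\OO_{X'}$ and $R'$ with invariants $\OO_X$ and $R$. Taking invariants is exact, and the lemma follows.
\end{proof}

\section{Fibres for an arbitrary shift}\label{sec:fibres}

We study the maps
$$\Phi_D:=(f_{ij})_{1\leq i\leq r,\ 1\leq j\leq Dd_i}:V_D\rightarrow\C^{Db}.$$
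Thus $\Phi_1=F_a$. The maps with $D$ large will be needed in Section \ref{sec:inv}.

\subsection{The rank of the differential}
For $\gamma\in V$, let $\Lambda_\gamma\subseteq\C[[u]]^r$ be the image of
$$\g[[u]]\rightarrow\C[[u]]^r,\qquad\eta\mapsto\big(\langle\nabla f_i(\gamma),\eta\rangle\big)_i.$$
Its codimension $\ell(\gamma)\in\mathbb{Z}_{\geq0}\cup\{\infty\}$ is the order of vanishing of $\nabla f_1(\gamma)\wedge\cdots\wedge\nabla f_r(\gamma)$ at $u=0$. Let $P_D\subseteq\C[[u]]^r$ be the space of tuples whose $i$-th entry is a polynomial of degree less than $Dd_i$.

\begin{lem}\label{lem:rank}
The following statements hold.
\begin{itemize}
\item[(i)] We have $\ell(\gamma)\geq\delta$ for all $\gamma\in V$.
\item[(ii)] We have $\ell(a+ux)\leq n$ for all regular $x\in\g$. Hence $\ell\leq n$ on a dense open subset of each $V_D$.
\item[(iii)] If $\gamma\in V_D$ and $\ell(\gamma)<\infty$, then $\Lambda_\gamma+P_D=\C[[u]]^r$.
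\end{itemize}
\end{lem}

\begin{proof}
The form $\pi_a$ has rank $2(n-\delta)$, and $\pi_\gamma\equiv\pi_a$ modulo $u$. Therefore $u^\delta$ divides $\pi_\gamma^{\wedge n}$, and (i) follows from \eqref{eq:Kostant}. If $x$ is regular, then $\pi_{a+ux}^{\wedge n}$ is a non-zero polynomial of degree $n$ in $u$. This gives (ii).

For (iii), the gradients define a map of sheaves $\g\otimes\OO(D-1)\rightarrow\bigoplus_i\OO(Dd_i-1)$ on $\PP^1$. Its cokernel is a torsion sheaf with stalk $\C[[u]]^r/\Lambda_\gamma$ at $u=0$. Its image is a quotient of $\g\otimes\OO(D-1)$, and so has vanishing $H^1$. The space $P_D$ of global sections of the target therefore surjects onto the sections of the cokernel, and hence onto this stalk.
\end{proof}

\subsection{An isotropy argument}
Fix a Borel subalgebra $\bb=\h\oplus\uu$ with group $B$. Recall the variety
$$\widetilde{\g}=G\times_B\bb=\{(x,\bb'):x\in\bb'\}$$
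and its smooth projection $\nu:\widetilde{\g}\rightarrow\h$. The fibres of $\nu$ carry a relative $2$-form $\omega$, whose pullback to $G\times(\lambda+\uu)$ is $d\langle x,g^{-1}dg\rangle$ for each $\lambda\in\h$. This form has degree one under the dilation of $x$. Each adjoint orbit $O$ has its symplectic form $\omega_O$, normalized to pull back to $d\langle x_0,g^{-1}dg\rangle$ along $g\mapsto\Ad_g(x_0)$.

\begin{lem}\label{lem:KKS}
Let $\Sigma$ be a smooth variety and $s:\Sigma\rightarrow\nu^{-1}(\lambda)$ a morphism. If the induced map $\bar s:\Sigma\rightarrow\g$ takes values in a single orbit $O$, then $s^*\omega=\bar s^*\omega_O$.
\end{lem}

\begin{proof}
Lift $s$ locally to $(g,x):\Sigma\rightarrow G\times(\lambda+\uu)$. Since $\bar s=\Ad_g(x)$, we have
$$\bar s^*\omega_O=d\langle x,g^{-1}dg\rangle+x^*\omega_O.$$
The variety $O\cap(\lambda+\uu)$ is Lagrangian in $O$, and all of its subvarieties are isotropic \cite[Theorem 3.3.7 and Proposition 1.3.30]{CG}. Hence $x^*\omega_O=0$.
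\end{proof}

\begin{prop}\label{prop:isotropy}
We have $\dim\Phi_D^{-1}(0)\leq Dn+\delta$.
\end{prop}

\begin{proof}
Let $Z$ be an irreducible component of $\Phi_D^{-1}(0)$. Let $Z'$ be the closure of $G\cdot Z$ in the space of $\g$-valued polynomials of degree at most $D$. Evaluation at $u=0$ shows that $\dim Z'\geq\dim Z+\dim Ga$. Each $\gamma\in Z'$ satisfies $F(\gamma(u))=F(a)$ for all $u$.

Let $K$ be an algebraic closure of $\C(Z')$, and view the generic point of $Z'$ as an element $\gamma\in\g(K(u))$. We claim that $\gamma$ lies in a Borel subalgebra defined over $K(u)$. Its semisimple part is geometrically conjugate to some $\lambda\in\h$. The group $G_\lambda$ is connected, and torsors under connected linear groups over $K(u)$ are trivial \cite[Theorem 1.9]{Steinberg}. We may therefore assume that $\gamma=\lambda+y$, where $y$ is nilpotent and commutes with $\lambda$. The limit of $\exp(ty)\bb$ as $t\rightarrow\infty$ is a $K(u)$-point of $G/B$ that contains both $\lambda$ and $y$. This proves the claim.

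The resulting $K(u)$-point extends to a morphism $\PP^1_K\rightarrow G/B$. By spreading out, we obtain a smooth irreducible variety $\Sigma$, \'etale over $Z'$, and a morphism $\beta:\Sigma\times\PP^1\rightarrow G/B$ such that $\gamma(u)\in\beta(u)$ at every point of $\Sigma\times\C$. The composite of $(\gamma,\beta):\Sigma\times\C\rightarrow\widetilde{\g}$ with $\nu$ takes finitely many values, and so is constant. Pulling back $\omega$ gives a family $\Omega_u$ of $2$-forms on $\Sigma$ that is polynomial in $u$. The map $(u^{-D}\gamma,\beta)$ is regular on $\Sigma\times(\PP^1\setminus\{0\})$, and its composite with $\nu$ depends only on $u$. It pulls $\omega$ back to $u^{-D}\Omega_u$. Thus $\Omega_u$ has degree at most $D$ in $u$, so that
$$\sum_{k=0}^{D+1}(-1)^k\binom{D+1}{k}\Omega_k=0.$$

After shrinking $\Sigma$, we may assume that $\gamma(k)$ stays in a single orbit $O_k$ for each $k\in\{0,\ldots,D+1\}$, with $O_0=Ga$. The map $\Sigma\rightarrow\prod_kO_k$ has injective differential. By Lemma \ref{lem:KKS}, it is isotropic for the symplectic form $\sum_k(-1)^k\binom{D+1}{k}\omega_{O_k}$. It follows that $\dim Z'\leq\frac12\dim Ga+(D+1)n$. We conclude that
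\[\dim Z\leq(D+1)n-(n-\delta)=Dn+\delta.\qedhere\]
\end{proof}

Let $\F^D\subseteq\C[V_D]$ be the subalgebra generated by the components of $\Phi_D$. Theorem \ref{thm:fibres} is the case $D=1$ of the following result.

\begin{thm}\label{thm:fibresD}
The image of $\Phi_D$ is the closed subvariety $\Spec\F^D\subseteq\C^{Db}$. It has dimension $Db-\delta$, and all fibres over it have pure dimension $Dn+\delta$.
\end{thm}

\begin{proof}
Identify $\C^{Db}$ with $uP_D$. The image of $d\Phi_D$ at $\gamma$ lies in $u(P_D\cap\Lambda_\gamma)$. By Lemma \ref{lem:rank}, this has codimension $\ell(\gamma)\geq\delta$ for general $\gamma$. Hence $\dim\F^D\leq Db-\delta$. Proposition \ref{prop:isotropy} now gives
$$\dim\Phi_D^{-1}(0)\leq Dn+\delta=\dim V_D-(Db-\delta)\leq\dim V_D-\dim\F^D.$$
Lemma \ref{lem:graded}(i) applies and forces equality throughout.
\end{proof}

\section{Invariants on the space of arcs}\label{sec:inv}

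Recall that $\F\subseteq\C[V]$ is generated by all $f_{ij}$, and that $\R$ is its algebraic closure in $\C[V]$. Both algebras are graded. Put $\kk:=u\g[u]$. The adjoint action of $\xi\in\kk$ gives the derivation $\partial_\xi$ of $\C[V]$ that sends $(\zeta,\cdot)$ to $([\xi,\zeta],\cdot)$. If $\xi\in\g u^p$, then $\partial_\xi$ lowers weight by $p$. The $f_{ij}$ are annihilated by $\g_a$ and by every $\partial_\xi$. Since we are in characteristic zero, the same is true of all elements of $\R$.

\subsection{Comparison with polynomial arcs}
The algebra $\F^D$ also involves the restrictions of the $f_{ij}$ with $j>D$. We show that these create no new algebraic elements of small weight.

\begin{lem}\label{lem:stable}
Let $h\in\C[V]$ be homogeneous of weight $w$, and let $D\geq w+n$. If $h$ is algebraic over $\F^D$, then $h\in\R$.
\end{lem}

\begin{proof}
Put $\nabla h:=\sum_{j=1}^w(\partial h/\partial\gamma_j)u^{1-j}$, so that $dh=(\nabla h,\cdot)$. We also have $df_{ij}=(u^{1-j}\nabla f_i(\gamma),\cdot)$. At a general $\gamma\in V_D$, the form $dh$ is a linear combination of the $df_{ij}$ on the tangent space of $V_D$. Hence there is an element $\zeta\in\g[u,u^{-1}]$ with $[\gamma,\zeta]=0$ and
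$$\zeta=\zeta_-+\nabla h+\zeta_+,\qquad\zeta_-\in u^{-D}\g[u^{-1}],\quad\zeta_+\in u\g[u].$$

Consider $\theta:=[\gamma,\nabla h+\zeta_+]=-[\gamma,\zeta_-]$. The second expression shows that $\theta\in\g[u^{-1}]$. The first then shows that $\theta$ is the component of $[\gamma,\nabla h]$ in $\g[u^{-1}]$. In particular, $\theta$ is a polynomial function of $\gamma_1,\ldots,\gamma_w$. The identity $\langle\gamma,\theta\rangle=0$ holds for general $\gamma\in V_D$, and so for all such $\gamma$. Since $D>w$, its part linear in $\gamma_D$ reads $\langle\gamma_D,\theta\rangle=0$. Thus $\theta=0$.

For general $\gamma$ we have $\ell(\gamma)\leq n$, so the $\nabla f_i(\gamma)$ form a basis of the centralizer of $\gamma$ over $\C((u))$. Write $\nabla h+\zeta_+=\sum_iz_i\nabla f_i(\gamma)$. Cramer's rule gives $z_i\in u^{1-w-n}\C[[u]]$. It follows that $dh$ is a linear combination of the $df_{ij}$ with $j\leq w+n$. These $f_{ij}$ belong to the subalgebra $\C[V_D]$ of $\C[V]$, and so $h$ is algebraic over them.
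\end{proof}

\subsection{Invariants modulo a function}
A $G$-Higgs bundle on $\PP^1$ with values in $\OO(D)$ is a $G$-bundle $E$ together with a section of $\mathrm{ad}(E)\otimes\OO(D)$. The Hitchin map applies $f_1,\ldots,f_r$ to this section. We use the following form of its properness, taken from \cite[Theorem C]{dCFFM} (see also \cite{Faltings} and \cite[Section 2.8]{Schmitt}).

\begin{thm}\label{thm:Hitchin}
Let $D\geq1$. The semistable, topologically trivial $G$-Higgs bundles on $\PP^1$ with values in $\OO(D)$ form an algebraic stack $\mathcal{M}$ of finite type. It has a quasi-projective good moduli space $M$, and the Hitchin map $M\rightarrow\bigoplus_iH^0(\PP^1,\OO(Dd_i))$ is proper.
\end{thm}

For a good moduli space $q:\mathcal{X}\rightarrow X$, the functor $q_*$ is exact on quasi-coherent sheaves and $q_*\OO_{\mathcal{X}}=\OO_X$. A normal integral stack that is finite over $\mathcal{M}$ has a good moduli space, which is a normal variety finite over $M$ \cite[Lemma 4.14 and Theorem 4.16]{Alper}.

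\begin{prop}\label{prop:key}
Let $\Delta\in\F\setminus\{0\}$ and $\phi\in\C[V]^{\g_a}$ be homogeneous. If $\partial_\xi\phi\in\Delta\C[V]$ for all $\xi\in\kk$, then
$$\phi=h+\Delta\phi'$$
for some $h\in\R$ and $\phi'\in\C[V]^{\g_a}$, where $h$ and $\Delta\phi'$ are homogeneous of the same weight as $\phi$.
\end{prop}

\begin{proof}
Choose $D$ to exceed the weights of $\phi$ and $\Delta$ by at least $n$. Let $A$ be the integral closure of $\F^D$ in $\C[V_D]$. Lemma \ref{lem:graded} applies to $A$, by Theorem \ref{thm:fibresD}. The plan is to realize $\phi$ modulo $\Delta$ as a function on a scheme that is proper over $\Spec A$.

\emph{Step 1: extension over the orbit closure.} The boundary of $Ga$ has codimension at least two in $\overline{Ga}$. Hence $\widetilde{O}:=\Spec\C[G/G_a^\circ]$ is a normal $G$-variety that is finite over $\overline{Ga}$. Put
$$\widetilde{V}:=\widetilde{O}\times_{\g}\big(\g[u]/u^{D+1}\big)=\widetilde{O}\times\g^D.$$
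The connected group $G_D:=G(\C[u]/u^{D+1})$ acts on $\widetilde{V}$. We identify $V_D$ with the fibre over the base point of $G/G_a^\circ$. Restriction to this fibre is an isomorphism $\C[\widetilde{V}]^G\cong\C[V_D]^{\g_a}$. Let $\widetilde{\phi}$ and $\Delta$ denote the extensions of $\phi$ and $\Delta$. The second of these is $G_D$-invariant.

For $\xi\in\kk$, the value of $\partial_\xi\widetilde{\phi}/\Delta$ at $g\cdot\gamma$ is $(\partial_{\Ad_{g^{-1}}\xi}\phi/\Delta)(\gamma)$, where $g\in G$ and $\gamma\in V_D$. By hypothesis, this quotient is therefore regular on $G/G_a^\circ\times\g^D$, which has the same regular functions as $\widetilde{V}$. It follows that the class of $\widetilde{\phi}$ in $\C[\widetilde{V}]/\Delta$ is $G_D$-invariant. In other words, it is a section of $\OO/\Delta$ on the stack $[\widetilde{V}/G_D]$.

\emph{Step 2: a proper model.} Restricting Higgs bundles to $\Spec\C[u]/u^{D+1}$ defines a morphism $\mathcal{M}\rightarrow[(\g[u]/u^{D+1})/G_D]$. Let $\widetilde{\mathcal{M}}$ be its base change to $[\widetilde{V}/G_D]$. This stack is finite over $\mathcal{M}$. The trivial $G$-bundle on $\PP^1$ is rigid, and every Higgs field on it is semistable. The locus in $\widetilde{\mathcal{M}}$ where the bundle is trivial is therefore an open substack isomorphic to $[\widetilde{V}/G]$. Let $\mathcal{X}$ be the normalization of its closure, and let $X$ be the good moduli space of $\mathcal{X}$. Then $X$ is a normal variety, proper over the Hitchin base, and there is a natural morphism $V_D\rightarrow X$.

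We claim that $\Gamma(X,\OO_X)=A$. A regular function on $X$ is determined by its pullback to $V_D$. By properness, it is integral over the coordinate algebra of the Hitchin base, whose image in $\C[V_D]$ is $\F^D$. It thus belongs to $A$. Conversely, an element of $A$ is $\g_a$-invariant, and so defines a function on $[\widetilde{V}/G]$. This function satisfies a monic equation with regular coefficients on the normal stack $\mathcal{X}$, and so extends to $\mathcal{X}$. The claim follows, and $X\rightarrow\Spec A$ is proper.

\emph{Step 3: descent to the base.} Pull the section of Step 1 back along $\mathcal{X}\rightarrow[\widetilde{V}/G_D]$. Since $X$ is a good moduli space, we obtain a section of $\OO_X/\Delta$. Its pullback to $V_D$ is the class of $\phi$. Let $\p\subseteq A$ be a prime of height one. Lemma \ref{lem:Raynaud}, applied over $A_\p$, gives an element $h_\p\in A_\p$ with
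$$\phi\in h_\p+\Delta\,\C[V_D]_\p.$$
Let $\rho:\C[V_D]\rightarrow A$ be a graded retraction and put $h:=\rho(\phi)$. Then $h\in h_\p+\Delta A_\p$, and so $\phi-h\in\Delta\,\C[V_D]_\p$ for every such $\p$. Each irreducible factor of $\Delta$ in $\C[V_D]$ lies over one of these primes, by Lemma \ref{lem:graded}(i). Hence $\phi':=(\phi-h)/\Delta$ is a polynomial. Lemma \ref{lem:stable} shows that $h\in\R$, and so $\phi'$ is $\g_a$-invariant.
\end{proof}

\begin{cor}\label{cor:inv}
An element of $\C[V]^{\g_a}$ belongs to $\R$ if and only if it is annihilated by $\partial_\xi$ for all $\xi\in\kk$.
\end{cor}

\begin{proof}
Given a homogeneous invariant $\phi$, apply Proposition \ref{prop:key} with a $\Delta$ of larger weight than $\phi$. Then $\phi'=0$. The converse was noted above.
\end{proof}

\subsection{Restriction to $\g$}
Let $\R_a\subseteq S(\g)$ be the image of $\R$ under restriction to $V_1=\g$.

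\begin{prop}\label{prop:restrict}
The algebra $\R_a$ is normal and finite over $\F_a$. The kernel of $\R\rightarrow\R_a$ is generated by the $f_{ij}$ with $j>d_i$.
\end{prop}

\begin{proof}
Fix $N>n$, so that $N\geq d_i$ for all $i$, and consider $\Psi:=(f_{ij})_{j\leq N}:V_N\rightarrow\C^{rN}$. Let $A^N$ be the integral closure in $\C[V_N]$ of the algebra generated by the components of $\Psi$. Let $I^N\subseteq A^N$ be the ideal generated by the $rN-b$ elements $f_{ij}$ with $d_i<j\leq N$, and let $T\subseteq V_N$ be their zero scheme. Note that $V_1\subseteq T$.

The image of $d\Psi$ at $\gamma$ is the reduction of $u\Lambda_\gamma$ modulo $u^{N+1}$. If $\ell(\gamma)\leq n$, then $u^N\C[[u]]^r\subseteq\Lambda_\gamma$, and this image has codimension $\ell(\gamma)\geq\delta$. Hence $d\Psi$ has rank at most $rN-\delta$ everywhere, and $\dim A^N\leq rN-\delta$.

Choose a Borel subalgebra containing $a$ and a regular nilpotent element $e$ in it. The point $\gamma^0:=a+ue$ lies in $\Psi^{-1}(0)$. Lemma \ref{lem:rank}(ii) and (iii), with $D=1$, show that the equations of $T$ have linearly independent differentials at $\gamma^0$. So $T$ is smooth at $\gamma^0$, of codimension $rN-b$. The intersection $\Psi^{-1}(0)\cap V_1=F_a^{-1}(0)$ has codimension $b-\delta$ in $V_1$, by Theorem \ref{thm:fibres}. Since $T$ is smooth at $\gamma^0$, every component of $\Psi^{-1}(0)$ through $\gamma^0$ has codimension at least $b-\delta$ in $T$. Its codimension in $V_N$ is then at least $rN-\delta$. Lemma \ref{lem:pure} therefore applies to $A^N$ at $\gamma^0$, and we draw two conclusions.

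First, $\R=\bigcup_NA^N$. Indeed, let $g\in\R$ be homogeneous. For $N$ large, there is a non-zero $q\in A^N$ with $qg\in A^N$. Lemma \ref{lem:pure}, applied to the ideal $(q)$, gives $sg\in A^N$ for some $s\in A^N$ with non-zero constant term. Taking the component of lowest weight gives $g\in A^N$.

Second, the localization of $A^N/I^N$ at its homogeneous maximal ideal embeds in the regular local ring $\OO_{T,\gamma^0}$, and each of its ideals is contracted from that ring. It is thus a domain. It is also normal: if $g/q$ is integral over it, then $g\in q\OO_{T,\gamma^0}$, and so $q$ divides $g$. As $A^N/I^N$ is graded, it is itself a normal domain. Its dimension is the generic rank of $d\Psi$ on $T$ near $\gamma^0$, which is at most $(rN-\delta)-(rN-b)=b-\delta$. The image of $A^N/I^N$ in $\C[V_1]$ contains $\F_a$, which has dimension $b-\delta$. Hence $A^N/I^N\rightarrow\C[V_1]$ is injective. This proves the statement about the kernel.

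Finally, the normal algebras $A^N/I^N$ form an increasing chain in the integral closure of $\F_a$ in $S(\g)$. That closure is a finite $\F_a$-module, so the chain stabilizes at $\R_a$.
\end{proof}

\section{Quantization}\label{sec:quant}

\subsection{A module at the critical level}\label{sub:module}
Let $\widehat{\g}=\g((u))\oplus\C\mathbf{1}$ be the affine Kac--Moody algebra at the critical level, so that
$$[yu^p,y'u^q]=[y,y']u^{p+q}-\tfrac12\,p\,\delta_{p+q,0}\langle y,y'\rangle\mathbf{1}.$$
For $\xi\in u\g[[u]]$, the function $(\xi,\cdot)$ has the constant value $\psi(\xi):=(\xi,a)$ on $V$. This defines a character $\psi$ of $u\g[[u]]$. Let $\M$ be the $\widehat{\g}$-module induced from $\psi$, with $\mathbf{1}$ acting as the identity. We identify $\M$ with $U(\mm)$.

Give $\g u^p$ weight $1-p$, and let $\M_w$ be the span of the monomials in $\mm$ of total weight at most $w$. Thus $\M_w=0$ for $w<0$. The bracket of two elements of weights $w$ and $w'$ is an element of weight $w+w'-1$, plus a scalar if $w+w'=2$. Hence $\gr\M=S(\mm)=\C[V]$ as algebras. Write $\sigma_w$ for the symbol map from $\M_w$ to the weight $w$ part of $\C[V]$. For $\xi\in\kk$, let $d_\xi$ be the operator $\xi-\psi(\xi)$ on $\M$.

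\begin{lem}\label{lem:Leibniz}
Let $v\in\M_w$ and $\xi\in\g u^p$, with $p\geq1$.
\begin{itemize}
\item[(i)] We have $d_\xi v\in\M_{w-p}$ and $\sigma_{w-p}(d_\xi v)=\partial_\xi\sigma_w(v)$.
\item[(ii)] There are finitely many elements $\eta_s\in\g u^{q_s}$ and $v_s\in\M_{w-p+q_s-1}$, with $q_s\geq1$, such that
$$d_\xi(vv')=(d_\xi v)v'+v(d_\xi v')+\sum_sv_s(d_{\eta_s}v')\quad\text{for all }v'\in\M.$$
\end{itemize}
\end{lem}

\begin{proof}
Both statements hold for $v=1$, and we use induction on the length of a monomial $v=xv_1$, where $x\in\mm$ is homogeneous. We have
$$d_\xi(xv_1v')=x\,d_\xi(v_1v')+[\xi,x]v_1v'.$$
If $[\xi,x]\in\mm\oplus\C\mathbf{1}$, both statements follow at once from those for $v_1$. Otherwise $\eta:=[\xi,x]$ lies in $\g u^q$ for some $q\geq1$. Then $x$ has weight $p-q+1$, so $v_1\in\M_{w-p+q-1}$. The last term above equals $\psi(\eta)v_1v'+d_\eta(v_1v')$. Here $\psi(\eta)$ is the function $(\eta,\cdot)$ on $V$ and vanishes unless $q=1$, while $d_\eta v_1\in\M_{w-p-1}$ by induction. Taking $v'=1$ gives (i). Expanding $d_\eta(v_1v')$ by induction gives (ii), with $v_1(d_\eta v')$ as one of the terms in the sum.
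\end{proof}

The endomorphisms of $\M$ are the right multiplications by elements $v$ that satisfy $d_\xi v=0$ for all $\xi\in\kk$. The elements of $\g_a\subseteq\mm$ have this property. We may therefore take
$$\E:=\{v\in U(\mm):[\g_a,v]=0\text{ and }d_\xi v=0\text{ for all }\xi\in\kk\}$$
as the algebra in Theorem \ref{thm:affine}, with the filtration induced from $\M$. The evaluation homomorphism $\ev:U(\mm)\rightarrow U(\g)$ sets $u^{-1}=0$. It is filtered and $\g$-equivariant, and $\gr(\ev)$ is restriction from $V$ to $V_1$.

We use the Feigin--Frenkel theorem in the following form (see \cite{FF} and \cite[Chapters 3 and 4]{Frenkel}). For each $i$ and $j$, the completed enveloping algebra of $\widehat{\g}$, taken modulo $\mathbf{1}-1$, contains a central element $S_{ij}$ that is a possibly infinite combination of monomials
$$(y_1u^{p_1})\cdots(y_mu^{p_m}),\qquad m\leq d_i,\quad p_1+\cdots+p_m=d_i-j.$$
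The terms with $m=d_i$, read as a function of $\gamma\in\g((u))$ through $(\cdot,\cdot)$, add up to the coefficient of $u^j$ in $f_i(\gamma)$. Put $\hat f_{ij}:=S_{ij}\cdot1\in\M$ for $j\geq1$.

\begin{lem}\label{lem:FF}
The element $\hat f_{ij}$ is central in $\E$ and belongs to $\M_j$, with $\sigma_j(\hat f_{ij})=f_{ij}$. If $j>d_i$, then $\ev(\hat f_{ij})=0$.
\end{lem}

\begin{proof}
The element $S_{ij}$ acts on $\M$ as right multiplication by $\hat f_{ij}$, and it commutes with all endomorphisms of $\M$. This gives the first assertion. By Lemma \ref{lem:Leibniz}(i), each $\zeta\in\g u^p$ shifts the filtration by $1-p$ and acts on $\gr\M$ as multiplication by $(\zeta,\cdot)$. A monomial of length $m$ in $S_{ij}$ has weight $m-d_i+j$, which gives the second assertion. Finally, we may reorder the monomials so that $p_1\leq\cdots\leq p_m$, and this does not change the total degree in $u$. If $j>d_i$, then $p_1<0$ in every term. Hence $\hat f_{ij}\in u^{-1}\mm\cdot U(\mm)=\ker(\ev)$.
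\end{proof}

\subsection{Lifting the invariants}\label{sub:lift}
We construct elements of $\E$ by successive approximation. For $k\geq0$, put
$$\M_w^k:=\{v\in\M_w:[\g_a,v]=0\text{ and }d_\xi v\in\M_{w-p-k}\text{ for all }p\geq1,\ \xi\in\g u^p\}.$$
Then $\M_w^0=\M_w^{\g_a}$, and $\M_w^k=\E\cap\M_w$ for $k\geq w$. We also have
\begin{equation}\label{eq:shift}
\M_w^{k}\cap\M_{w-s}=\M_{w-s}^{k-s}\qquad(0\leq s\leq k).
\end{equation}
For $v\in\M_w^k$, define a linear map $\epsilon_w^k(v):\kk\rightarrow\C[V]$ by sending $\xi\in\g u^p$ to $\sigma_{w-p-k}(d_\xi v)$. It vanishes if and only if $v\in\M_w^{k+1}$. Write $\partial\phi$ for the map $\xi\mapsto\partial_\xi\phi$. Lemma \ref{lem:Leibniz}(i) gives
\begin{equation}\label{eq:exact}
\epsilon_w^k(v)=\partial\sigma_{w-k}(v)\qquad\text{for }v\in\M^0_{w-k}.
\end{equation}
If $v\in\M_w^k$ and $v'\in\M_{w'}^k$, then the sum in Lemma \ref{lem:Leibniz}(ii) lies in $\M_{w+w'-p-k-1}$. Hence $vv'\in\M^k_{w+w'}$ and
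\begin{equation}\label{eq:der}
\epsilon^k_{w+w'}(vv')=\sigma_{w'}(v')\,\epsilon_w^k(v)+\sigma_w(v)\,\epsilon^k_{w'}(v').
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Corollary \ref{cor:inv} identifies $\R$ with the algebra of invariants, and so $\gr\E\subseteq\R$ by Lemma \ref{lem:Leibniz}(i). For the opposite inclusion, it suffices to prove the following for all $k\geq1$.
\begin{itemize}
\item[$(*_k)$] Every homogeneous $g\in\R$ of weight $w$ is equal to $\sigma_w(v)$ for some $v\in\M_w^k$.
\end{itemize}
The symmetrization map $\varpi:S(\mm)\rightarrow U(\mm)$ is $\g$-equivariant, so $v=\varpi(g)$ proves $(*_1)$. Assume $(*_k)$, and consider the $\R$-module
$$H:=\mathrm{Hom}_\C(\kk,\C[V])\big/\partial\big(\C[V]^{\g_a}\big).$$

We claim that the class $o(g)\in H$ of $\epsilon_w^k(v)$ does not depend on the lift $v$ of $g$. Let $v'$ be the difference of two lifts, so that $v'\in\M_{w-1}^{k-1}$. Suppose that $v'\in\M_{w-s}^{k-s}$ for some $s$ with $1\leq s<k$. Then $\sigma_{w-s}(v')\in\R$, by Corollary \ref{cor:inv}. By $(*_k)$, this symbol has a lift in $\M_{w-s}^k\subseteq\M_w^{k+1}$. Subtracting the lift leaves $\epsilon_w^k(v')$ unchanged, and by \eqref{eq:shift} it moves $v'$ into $\M_{w-s-1}^{k-s-1}$. We eventually reach $v'\in\M_{w-k}^0$, and the claim follows from \eqref{eq:exact}.

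By \eqref{eq:der}, the map $o:\R\rightarrow H$ is a derivation. It vanishes on $\F$, by Lemma \ref{lem:FF}. Let $g\in\R$ be homogeneous, and let $P(g)=0$ be a homogeneous equation of least degree with coefficients in $\F$. Then $P'(g)\neq0$ and $P'(g)o(g)=0$. Since $P'(g)$ is homogeneous and algebraic over $\F$, it divides some non-zero homogeneous $\Delta\in\F$ in $\R$. Thus
$$\Delta\,\epsilon_w^k(v)=\partial\phi$$
for some $\phi\in\C[V]^{\g_a}$. We may take $\phi$ to be homogeneous, with weight exceeding that of $\Delta$ by $w-k$. Proposition \ref{prop:key} gives $\phi=h+\Delta\phi'$ with $h\in\R$. It follows that $\epsilon_w^k(v)=\partial\phi'$, where $\phi'\in\C[V]^{\g_a}$ has weight $w-k$. By \eqref{eq:exact}, the element $v-\varpi(\phi')$ is a lift of $g$ in $\M_w^{k+1}$. This proves $(*_{k+1})$, and hence $\gr\E=\R$.

Suppose finally that $v\in\E$ is not central. Let $m$ be the least integer such that $[v,\E\cap\M_w]\subseteq\M_{w+m}$ for all $w$. Then $[v,\cdot]$ induces a non-zero derivation of $\gr\E=\R$, of degree $m$. This derivation annihilates every $f_{ij}$, by Lemma \ref{lem:FF}. That is impossible, because $\R$ is a domain algebraic over $\F$.
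\end{proof}

\begin{cor}\label{cor:Ca}
The algebra $\mathcal{C}_a:=\ev(\E)\subseteq U(\g)^{\g_a}$ is commutative, and $\gr\mathcal{C}_a=\R_a$.
\end{cor}

\begin{proof}
Theorem \ref{thm:affine} gives commutativity and the inclusion $\R_a\subseteq\gr\mathcal{C}_a$. Given a non-zero element of $\mathcal{C}_a$, choose a preimage $v\in\E\cap\M_w$ with $w$ minimal. Suppose that $\sigma_w(v)$ vanishes on $V_1$. Proposition \ref{prop:restrict} then gives $\sigma_w(v)=\sum_{j>d_i}g_{ij}f_{ij}$, with $g_{ij}\in\R$ of weight $w-j$. Lift each $g_{ij}$ to $\hat g_{ij}\in\E\cap\M_{w-j}$. By Lemma \ref{lem:FF}, the element $v-\sum\hat g_{ij}\hat f_{ij}$ is a preimage in $\M_{w-1}$, which is a contradiction. The symbol of $\ev(v)$ is therefore the restriction of $\sigma_w(v)$ to $V_1$, and this lies in $\R_a$.
\end{proof}

\subsection{Rigidity}\label{sub:rigid}
Let $A$ be a commutative algebra. A bilinear map $c:A\times A\rightarrow A$ is a \emph{cocycle} if
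$$g\,c(h,l)-c(gh,l)+c(g,hl)-c(g,h)\,l=0$$
for all $g,h,l\in A$. It is a \emph{coboundary} if it has the form
$$\mathsf{d}\theta(g,h):=g\,\theta(h)+\theta(g)\,h-\theta(gh)$$
for a linear map $\theta:A\rightarrow A$. It is \emph{bidifferential} if it is a differential operator of bounded order in each argument, in the sense of Grothendieck. Such operators pull back uniquely along \'etale morphisms. On a smooth variety, those of a given order are the sections of a vector bundle.

\begin{lem}\label{lem:cocycle}
Let $Y=\Spec A$ be a normal variety that admits a finite surjective morphism $\tau:\C^m\rightarrow Y$. Then every symmetric bidifferential cocycle $c$ on $A$ is a coboundary.
\end{lem}

\begin{proof}
We first record two properties of $Y$. Let $\mathcal{T}$ be its tangent sheaf, which is reflexive, and let $\omega_Y$ be the canonical bundle of $Y_\reg$. The complement of $\tau^{-1}(Y_\reg)$ in $\C^m$ has codimension at least two, so $\tau^*\omega_Y$ is trivial.

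Over $Y_\reg$, the trace of differential forms exhibits $\mathcal{T}=\Omega^{m-1}\otimes\omega_Y^{-1}$ as a direct summand of $\tau_*(\Omega^{m-1}\otimes\tau^*\omega_Y^{-1})\cong\tau_*\OO^{\oplus m}$. By reflexivity, $\mathcal{T}$ is a direct summand of $\tau_*\OO^{\oplus m}$ on all of $Y$. If $Z\subseteq Y$ is closed of codimension at least three, then $H^1(\C^m\setminus\tau^{-1}(Z),\OO)=0$. Therefore
\begin{equation}\label{eq:vanish}
H^1(Y\setminus Z,\mathcal{T})=0.
\end{equation}

Taking norms shows that a power of $\omega_Y$ is trivial. If $R_\tau$ is the ramification divisor, then $K_{\C^m}-R_\tau=\tau^*K_Y$ and the pair $(\C^m,-R_\tau)$ is klt. Hence $Y$ is klt \cite[Proposition 5.20]{KM}. A klt variety has quotient singularities away from a closed subset $Z$ of codimension at least three \cite[Proposition 9.3]{GKKP}. By Artin approximation \cite{Artin}, each point of $Y\setminus Z$ then has an \'etale neighbourhood $U=U'/\Gamma$ of the following kind: $U'$ is smooth and affine, $\Gamma$ is finite, and $U'\rightarrow U$ is \'etale over $U_\reg$.

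For $U$ \'etale over $Y$, let $\mathcal{S}(U)$ be the set of differential operators $\theta$ on $U_\reg$ with $\mathsf{d}\theta=c$. These sets form a sheaf, and $\mathcal{T}(U)$ acts simply transitively on $\mathcal{S}(U)$ whenever the latter is non-empty. We claim that it is non-empty for $U=U'/\Gamma$ as above. Pull $c$ back to the preimage of $U_\reg$ in $U'$. The complement of this preimage has codimension at least two, so $c$ extends to a $\Gamma$-invariant symmetric bidifferential cocycle on $U'$. Such a cocycle defines a commutative square-zero extension of $\C[U']$, which splits because $U'$ is smooth. Thus $c=\mathsf{d}\theta$ on $U'$. The identity
$$\theta(gh)-g\,\theta(h)=\theta(g)\,h-c(g,h)$$
shows that $\theta$ is a differential operator. Its average over $\Gamma$ descends to an element of $\mathcal{S}(U)$, which proves the claim.

It follows that $\mathcal{S}$ is a $\mathcal{T}$-torsor over $Y\setminus Z$. \'Etale and Zariski cohomology agree for coherent sheaves, so \eqref{eq:vanish} provides a global section $\theta$. This section acts on $\Gamma(Y_\reg\setminus Z,\OO)=A$ and satisfies $\mathsf{d}\theta=c$.
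\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Lemma \ref{lem:graded} gives a graded retraction $\rho:S(\g)\rightarrow A$. A general linear subspace of $\g$ of dimension $\dim A$ meets the zero locus of $A_+$ only at the origin. It is therefore finite and surjective over $\Spec A$, and Lemma \ref{lem:cocycle} applies to $A$.

Choose a linear bijection $q:A\rightarrow\mathcal{C}$ such that $q(1)=1$ and $q(g)$ has symbol $g$ for all non-zero homogeneous $g$. Write
$$q(g)q(h)=q\Big(gh+\sum_{k\geq1}m_k(g,h)\Big),$$
where $m_k$ lowers degree by $k$. Suppose that $m_1=\cdots=m_{k-1}=0$. Then $m_k$ is a symmetric cocycle, because $\mathcal{C}$ is commutative and associative. We will show that it is a coboundary.

Let $\varpi:S(\g)\rightarrow U(\g)$ be symmetrization. One has
$$\varpi(\phi)\varpi(\phi')=\varpi\Big(\sum_{p\geq0}B_p(\phi,\phi')\Big),$$
where $B_0$ is multiplication and $B_p$ is a bidifferential operator that lowers degree by $p$ \cite{Gutt}. Write $\varpi^{-1}q=\sum_{j\geq0}q_j$, where $q_j:A\rightarrow S(\g)$ lowers degree by $j$ and $q_0$ is the inclusion. For $1\leq j\leq k$, comparing degrees gives
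\begin{equation}\label{eq:qj}
m_j(g,h)=g\,q_j(h)+q_j(g)\,h-q_j(gh)+\sum_{\substack{s+t+p=j\\ s,t<j}}B_p(q_s(g),q_t(h)).
\end{equation}
If $j<k$, the left side is zero. The equation then expresses the commutator of $q_j$ with multiplication by $g$ in terms of $q_0,\ldots,q_{j-1}$. Induction on $j$ shows that $q_j$ is a differential operator of $A$-modules for all $j<k$. Now take $j=k$ in \eqref{eq:qj} and apply $\rho$. We obtain $m_k=\mathsf{d}(\rho q_k)+c$, where $c$ is bidifferential. This $c$ is a symmetric cocycle, and hence a coboundary by Lemma \ref{lem:cocycle}.

Thus $m_k=\mathsf{d}\theta$. Passing to a homogeneous component, we may assume that $\theta$ lowers degree by $k$. Replacing $q$ by $q\circ(\mathrm{id}-\theta)$ makes $m_1,\ldots,m_k$ vanish. This replacement does not change $q$ in degrees less than $k$. The procedure therefore converges in each degree, and its limit is the required isomorphism $Q$.
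\end{proof}

\subsection{Proof of the main theorem}\label{sub:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:restrict}, the graded algebra $\R_a$ is normal and finite over $\F_a$. By Theorem \ref{thm:fibres} and Lemma \ref{lem:graded}, all fibres of $\g\rightarrow\Spec\R_a$ have dimension $\dim\g-\dim\R_a$. Corollary \ref{cor:Ca} and Theorem \ref{thm:rigid} now give an algebra isomorphism $Q:\R_a\rightarrow\mathcal{C}_a\subseteq U(\g)^{\g_a}$ that is right inverse to the symbol map. Let $Q_a$ be its restriction to $\F_a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
The first statement in (i) follows from Theorem \ref{thm:fibres} and Lemma \ref{lem:graded}(iii). The second is obtained by lifting a homogeneous basis to $U(\g)$. In types $A$ and $C$, the algebra $\gr\mathcal{A}_a=\F_a$ is polynomial \cite{FM,MY}.

For (ii), note that $\mathcal{C}_a$ is finite over $Q_a(\F_a)$. The given character thus extends to $\mathcal{C}_a$, with kernel $\mathfrak{n}$ say. It suffices to show that $U(\g)\mathfrak{n}\neq U(\g)$. Let $\mathcal{P}\subseteq\R_a$ be a graded Noether normalization. By Lemma \ref{lem:graded}, the $\mathcal{P}$-module $S(\g)$ is free and has $\R_a$ as a graded direct summand. Lifting bases shows that $\mathcal{C}_a$ is a direct summand of the right $Q(\mathcal{P})$-module $U(\g)$. Putting $\mathfrak{q}:=\mathfrak{n}\cap Q(\mathcal{P})$, we get $U(\g)\mathfrak{q}\cap\mathcal{C}_a=\mathcal{C}_a\mathfrak{q}$. The ring $\mathcal{C}_a/\mathcal{C}_a\mathfrak{q}$ is Artinian, so some $v\in\mathcal{C}_a\setminus\mathcal{C}_a\mathfrak{q}$ satisfies $\mathfrak{n}v\subseteq\mathcal{C}_a\mathfrak{q}$. If $1\in U(\g)\mathfrak{n}$, then $v\in U(\g)\mathfrak{q}$, which is a contradiction.
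\end{proof}

\section{Examples}\label{sec:examples}
We illustrate Theorem \ref{thm:fibres} for two singular shifts. The second shows why Theorem \ref{thm:main} requires more than commuting lifts of generators.

\subsection{The case $\g=\mathfrak{sl}_3(\C)$}
Let $a$ be the matrix unit $e_{13}$, so that $b=5$, $r=2$, and $\delta=1$. Take $f_1(x)=\mathrm{tr}(x^2)$ and $f_2(x)=\mathrm{tr}(x^3)$. Since $a^2=0$, we have
$$F_a(x)=\big(2x_{31},\ \mathrm{tr}(x^2),\ 0,\ 3(x^2)_{31},\ \mathrm{tr}(x^3)\big).$$
The image is a hyperplane in $\C^5$. The zero fibre consists of the nilpotent matrices with $x_{31}=0$ and $x_{32}x_{21}=0$. Its two irreducible components are the sets of nilpotent elements in the two standard maximal parabolic subalgebras. Each has dimension $4=b-r+\delta$.

\subsection{The case $\g=\mathfrak{so}_{10}(\C)$}\label{sub:so10}
Let $a$ be nilpotent with Jordan blocks of sizes $3,3,2,2$, so that $b=25$ and $\delta=6$. Let $f_1,\ldots,f_4$ be the coefficients of $y^8,y^6,y^4,y^2$ in $\det(y-x)$, and let $f_5$ be the Pfaffian. Give $y$ weight $1$ and $u$ weight $2$.

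Use the quadratic form on $\C^{10}$ to view $y-a-ux$ as a bilinear form, and take its Schur complement on the four-dimensional space $\ker(a)$. The result is $y^2J-uX$, plus terms of weight at least $3$. Here $X$ is the skew form on $\ker(a)$ defined by $x$, and $J$ is a fixed skew form with radical $\mathrm{im}(a^2)$. Up to a non-zero scalar, the part of lowest weight in $\det(y-a-ux)$ is therefore
$$\mathrm{Pf}(y^2J-uX)^2=\big(u^2\,\mathrm{Pf}(X)-uy^2\alpha\big)^2,$$
where $\alpha$ is the value of $X$ on a suitable basis of $\mathrm{im}(a^2)$. The five functions $f_{2,1},f_{3,1},f_{4,1},f_{4,2},f_{5,1}$ thus vanish. Moreover, $f_{3,2}$, $f_{4,3}$, and $f_{5,2}$ are non-zero multiples of $\alpha^2$, $\alpha\,\mathrm{Pf}(X)$, and $\mathrm{Pf}(X)$. This gives a relation
\begin{equation}\label{eq:umbrella}
f_{4,3}^2=\kappa\,f_{3,2}\,f_{5,2}^2,\qquad\kappa\in\C^\times
\end{equation}
(compare the study of centralizers in \cite{CMsym}).

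By Theorem \ref{thm:fibres}, the image of $F_a$ is closed of dimension $19$. It is therefore the entire hypersurface \eqref{eq:umbrella} in $\C^{20}$, which is the product of a Whitney umbrella and $\C^{17}$. In particular, $\F_a$ is not normal and $S(\g)$ is not free over it. The function $\alpha$ lies in $\R_a$ but not in $\F_a$. Theorem \ref{thm:main} provides commuting lifts of the $f_{ij}$ for which \eqref{eq:umbrella} holds exactly in $U(\g)$.

\section*{Notation}
\begin{itemize}
\item $r$, $b$, $n$: the rank of $\g$, the dimension of a Borel subalgebra, and $b-r$
\item $a$, $\delta$: the shift, and $\frac12(\dim\g_a-r)$
\item $V$, $V_D$: the space $a+u\g[[u]]$, and its polynomials of degree at most $D$
\item $f_{ij}$: the coefficient of $u^j$ in $f_i(\gamma)$
\item $\Phi_D$, $\F^D$: the map given by the $f_{ij}$ on $V_D$, and the algebra generated by its components
\item $F_a=\Phi_1$, $\F_a=\F^1$: the Mishchenko--Fomenko map and subalgebra
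\item $\F$, $\R$: the subalgebra of $\C[V]$ generated by the $f_{ij}$, and its algebraic closure in $\C[V]$
\item $\R_a$: the restriction of $\R$ to $V_1=\g$
\item $\mm$, $\kk$: the Lie algebras $\g[u^{-1}]$ and $u\g[u]$
\item $\M$, $\E$: the induced module at the critical level, and its endomorphisms commuting with $\g_a$
\item $\mathcal{C}_a$: the image of $\E$ in $U(\g)$
\end{itemize}

\begin{thebibliography}{99}
\bibitem{Alper} J. Alper, Good moduli spaces for Artin stacks, \emph{Ann. Inst. Fourier} 63 (2013), 2349--2402.
\bibitem{Artin} M. Artin, Algebraic approximation of structures over complete local rings, \emph{Publ. Math. IH\'ES} 36 (1969), 23--58.
\bibitem{Bolsinov} A. V. Bolsinov, Commutative families of functions related to consistent Poisson brackets, \emph{Acta Appl. Math.} 24 (1991), 253--274.
\bibitem{dCFFM} M. A. de Cataldo, R. Fringuelli, A. Fernandez Herrero, and M. Mauri, Hitchin fibrations are Ng\^o fibrations, arXiv:2502.04966.
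\bibitem{CMbicone} J.-Y. Charbonnel and A. Moreau, Nilpotent bicone and characteristic submodule of a reductive Lie algebra, \emph{Transform. Groups} 14 (2009), 319--360.
\bibitem{CMindex} J.-Y. Charbonnel and A. Moreau, The index of centralizers of elements of reductive Lie algebras, \emph{Doc. Math.} 15 (2010), 387--421.
\bibitem{CMsym} J.-Y. Charbonnel and A. Moreau, The symmetric invariants of centralizers and Slodowy grading, \emph{Math. Z.} 282 (2016), 273--339.
\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation Theory and Complex Geometry}, Birkh\"auser, 1997.
\bibitem{CR} P. Crooks and M. R\"oser, On the fibres of Mishchenko--Fomenko systems, arXiv:1907.04429.
\bibitem{Faltings} G. Faltings, Stable $G$-bundles and projective connections, \emph{J. Algebraic Geom.} 2 (1993), 507--568.
\bibitem{FF} B. Feigin and E. Frenkel, Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras, \emph{Internat. J. Modern Phys. A} 7, Suppl. 1A (1992), 197--215.
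\bibitem{FFR} B. Feigin, E. Frenkel, and L. Rybnikov, Opers with irregular singularity and spectra of the shift of argument subalgebra, \emph{Duke Math. J.} 155 (2010), 337--363.
\bibitem{FFT} B. Feigin, E. Frenkel, and V. Toledano Laredo, Gaudin models with irregular singularities, \emph{Adv. Math.} 223 (2010), 873--948.
\bibitem{Frenkel} E. Frenkel, \emph{Langlands Correspondence for Loop Groups}, Cambridge University Press, 2007.
\bibitem{FT} E. Frenkel and C. Teleman, Self-extensions of Verma modules and differential forms on opers, \emph{Compos. Math.} 142 (2006), 477--500.
\bibitem{FM} V. Futorny and A. Molev, Quantization of the shift of argument subalgebras in type $A$, \emph{Adv. Math.} 285 (2015), 1358--1375.
\bibitem{GvS} M. Garay and D. van Straten, Classical and quantum integrability, \emph{Mosc. Math. J.} 10 (2010), 519--545.
\bibitem{Ginzburg} V. Ginzburg, The global nilpotent variety is Lagrangian, \emph{Duke Math. J.} 109 (2001), 511--519.
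\bibitem{GKKP} D. Greb, S. Kebekus, S. Kov\'acs, and T. Peternell, Differential forms on log canonical spaces, \emph{Publ. Math. IH\'ES} 114 (2011), 87--169.
\bibitem{Gutt} S. Gutt, An explicit $*$-product on the cotangent bundle of a Lie group, \emph{Lett. Math. Phys.} 7 (1983), 249--258.
\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.
\bibitem{Kostant} B. Kostant, Lie group representations on polynomial rings, \emph{Amer. J. Math.} 85 (1963), 327--404.
\bibitem{MF} A. S. Mishchenko and A. T. Fomenko, Euler equations on finite-dimensional Lie groups, \emph{Math. USSR-Izv.} 12 (1978), 371--389.
\bibitem{MY} A. Molev and O. Yakimova, Quantisation and nilpotent limits of Mishchenko--Fomenko subalgebras, \emph{Represent. Theory} 23 (2019), 350--378.
\bibitem{Moreau} A. Moreau, A remark on Mishchenko--Fomenko algebras and regular sequences, \emph{Selecta Math.} 24 (2018), 2651--2657.
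\bibitem{NO} M. Nazarov and G. Olshanski, Bethe subalgebras in twisted Yangians, \emph{Comm. Math. Phys.} 178 (1996), 483--506.
\bibitem{Ovsienko} S. Ovsienko, Strongly nilpotent matrices and Gelfand--Zetlin modules, \emph{Linear Algebra Appl.} 365 (2003), 349--367.
\bibitem{Raynaud} M. Raynaud, Sp\'ecialisation du foncteur de Picard, \emph{Publ. Math. IH\'ES} 38 (1970), 27--76.
\bibitem{Rybnikov} L. G. Rybnikov, The argument shift method and the Gaudin model, \emph{Funct. Anal. Appl.} 40 (2006), 188--199.
\bibitem{Schlessinger} M. Schlessinger, Rigidity of quotient singularities, \emph{Invent. Math.} 14 (1971), 17--26.
\bibitem{Schmitt} A. Schmitt, \emph{Geometric Invariant Theory and Decorated Principal Bundles}, European Mathematical Society, 2008.
\bibitem{Steinberg} R. Steinberg, Regular elements of semisimple algebraic groups, \emph{Publ. Math. IH\'ES} 25 (1965), 49--80.
\bibitem{Tarasov} A. A. Tarasov, On some commutative subalgebras of the universal enveloping algebra of the Lie algebra $\mathfrak{gl}(n,\C)$, \emph{Sb. Math.} 191 (2000), 1375--1382.
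\bibitem{Vinberg} E. B. Vinberg, On certain commutative subalgebras of a universal enveloping algebra, \emph{Math. USSR-Izv.} 36 (1991), 1--22.
\end{thebibliography}

\end{document}
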